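# Additive functions on quadratic polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** The converse part of the Erdős–Wintner theorem is settled for the values of an irreducible quadratic polynomial, with no restriction upon the additive function.

Call $f:\mathbb N\to\mathbb R$ *additive* when $f(mn)=f(m)+f(n)$ for every coprime pair $m,n$. Erdős and Wintner [4] characterised, by the convergence of three series, the additive functions which have a limiting distribution. The necessity of their condition reflects a principle of concentration: an additive function cannot often lie in one short interval unless it is close to a multiple of the logarithm. I examine this principle when $f$ is observed only on a sequence such as $n^2+1$.

Throughout, $G(n)=an^2+bn+c$ is irreducible in $\mathbb Z[n]$ and positive for $n\ge1$. Its discriminant is $\Delta$, and $\rho(k)$ counts its roots modulo $k$. The letters $p,q$ denote primes. Implied constants may depend upon $G$. Put
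$$W(f,x)=\min_{\lambda\in\mathbb R}\Big(\lambda^2+\sum_{p\le x}\frac{\rho(p)}p\min(1,|f(p)-\lambda\log p|)^2\Big).$$

With $\rho$ replaced by 1, Ruzsa [13], sharpening Halász [6], showed that $f(n)$ lies in a given unit interval for a proportion $\ll(1+W(f,x))^{-1/2}$ of the $n\le x$. On the shifted primes, the necessity of the three series is due to Hildebrand [7].

Polynomial values present a new obstacle. For a positive proportion of $n$, the number $G(n)$ has a prime factor which divides no earlier value, so that $f(G(n))$ can be prescribed at will. The limit theorems of Uždavinys [14] and Kátai [10] avoid this by a supplementary hypothesis of the type $f(p)\to0$. Klurman's mean value theorem [11] needs control of the large primes only on average, and he shows by an example how seriously they can interfere. So far as I know, no converse free of such hypotheses has been obtained for any irreducible polynomial of degree greater than one.

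**Theorem 1.** *There are positive constants $\varepsilon_0,W_0$, depending only upon $G$, with the following property. If $f$ is additive and $W(f,x)\ge W_0$, then no interval of length 1 contains $f(G(n))$ for more than $(1-\varepsilon_0)x$ of the integers $n\le x$.*

A bound tending to zero, like Ruzsa's, is impossible. We shall see that $W(f,x)$ may tend to infinity whilst $f(G(n))$ vanishes on a set of positive density.

The series appropriate to $G$ are
$$\sum_{|f(p)|>1}\frac{\rho(p)}p,\qquad \sum_{|f(p)|\le1}\frac{\rho(p)f(p)^2}p, \tag{1}$$
and
$$\sum_{|f(p)|\le1}\frac{\rho(p)f(p)}p. \tag{2}$$
Let $A(x)$ be the part of (2) with $p\le x$. The contribution of the large primes is
$$R(n)=\sum_{p^j\parallel G(n),\ p>n}f(p^j).$$
A real sequence is *tight* if, for each $\theta>0$, it is bounded outside a set of upper density less than $\theta$.

**Theorem 2.** *Let $f$ be any additive function.*

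*(i) The sequence $f(G(n))$ is tight if and only if the series (1) converge, $A(x)$ is bounded, and $R(n)$ is tight.*

*(ii) It has a limiting distribution on every arithmetic progression if and only if the series (1) and (2) converge and $R(n)$ has a limiting distribution on every arithmetic progression.*

In particular, a limiting distribution on the positive integers forces the series (1) to converge and (2) to have bounded partial sums. In contrast with the classical case, it does not force (2) to converge.

**Theorem 3.** *For each $G$ there is an additive $f$ such that $f(G(n))$ has a limiting distribution and (2) diverges.*

There is also an algebraic consequence.

**Corollary.** *Let $\mathcal A\subset\mathbb N$ have density 1, and let $p\nmid 2a\Delta$, $\rho(p)>0$. If $f$ is additive and $f(G(n))\to0$ along $\mathcal A$, then $f(p^j)=0$ for all $j\ge1$. Consequently some positive power of $p$ is a product of integer powers of the numbers $G(n)$, $n\in\mathcal A$.*

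The proof of Theorem 1 employs factorisations $G(n)=m\cdot sq\cdot m'$, where $m,m'$ are a little smaller than $x$ and $sq$ is a small power of $x$. It is this which confines the method to degree two. The joint distribution of $m$ and $m'$ is not needed. Each is nearly independent of $sq$, and they are distributed alike. If $f(G(n))$ is nearly constant, then the addition of $f(sq)$ fails to spread out $f(m)$, and so $f(sq)$ must be concentrated.

The Fejér kernel and the treatment of frequencies in Lemma 3 follow Halász [6] and Ruzsa [13]. Sieve weights were combined with this kernel by Elliott [3], in extending Ruzsa's bound to shifted primes.

I use the standard facts that $\rho$ is multiplicative and bounded on prime powers, that $\rho(p^j)=1+(\frac\Delta p)$ for $p\nmid2a\Delta$ and $j\ge1$, and that
$$\sum_{p\le u}\frac{\rho(p)}p=\log\log u+\text{constant}+O((\log u)^{-2}). \tag{3}$$

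Write $e(u)=e^{2\pi iu}$, and let $\rho_l(k)$ be the sum of $e(l\nu/k)$ over the roots $\nu$ of $G$ modulo $k$. For $1\le|l|\le X$ and any $\epsilon>0$, the sum of $\rho_l(k)$ over the multiples $k$ of $N$ in $(X,2X]$ is
$$\ll_\epsilon (l,N)^{1/20}(N^2/X)^{1/20}(X/N)^{1+\epsilon}\qquad(\Delta<0)$$
by Duke, Friedlander and Iwaniec [2, Proposition 1], and
$$\ll_\epsilon \big(X^{12/13}N^{-11/13}|l|^{1/13}+|l|\big)X^\epsilon\qquad(\Delta>0)$$
by Ngo [12, Theorem 1.1]. Summing over dyadic ranges, and estimating those below $|l|$ trivially, we have in either case
$$\sum_{k\le X,\ N\mid k}\rho_l(k)\ll|l|X^{24/25}\qquad(l\ne0,\ N\ge1). \tag{4}$$

Fix $\eta=10^{-4}$. For smooth $F$, compactly supported in $(0,\infty)$, put
$$\widehat F(\xi)=\int F(u)e(-\xi u)\,du,\qquad r(k)=\sum_{k\mid G(n)}F(n/x)-x\widehat F(0)\frac{\rho(k)}k.$$
The first lemma is a version of an estimate of Iwaniec [8] for $n^2+1$.

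**Lemma 1.** *If $|\beta_q|\le1$, then*
$$\sum_{k\le x^{1-8\eta}}\Big|\sum_{q\le x^{50\eta},\ q\nmid k}\beta_q\,r(kq)\Big|\ll x^{1-3\eta}.$$
*The constant depends upon $F$ only through its support and bounds for finitely many derivatives.*

*Proof.* For a root $\nu$ modulo $k$, set
$$r(k,\nu,q)=\sum_{n\equiv\nu\ (k),\ q\mid G(n)}F(n/x)-x\widehat F(0)\frac{\rho(q)}{kq}.$$
Then $r(kq)=\sum_\nu r(k,\nu,q)$. Since $\rho(k)\ll_\epsilon k^\epsilon$, by Cauchy's inequality it suffices to prove
$$\sum_k\sum_\nu\Big|\sum_q\beta_q\,r(k,\nu,q)\Big|^2\ll_\epsilon x^{1+\epsilon}.$$
We have $r(k,\nu,q)\ll1$. Moreover $\sum_q|r(k,\nu,q)|\ll(x/k)\log x$, since $G(n)$ has $O(\log x)$ prime factors. This disposes of the diagonal terms.

Let $H(\xi)=\xi\widehat F(\xi)$, a bounded function of bounded variation. Poisson summation gives
$$r(k,\nu,q)=\sum_{0<|l|<q}\frac1lH\Big(\frac{lx}{kq}\Big)\sum_{\nu'}e\Big(\frac{l\nu'}{kq}\Big)+O(x^{-10}),$$
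where $\nu'$ runs over the roots modulo $kq$ which reduce to $\nu$. The truncation is permissible because $x/k\ge x^{8\eta}$. By the Chinese remainder theorem, a pair $q_1\ne q_2$ contributes, apart from its coefficient and a negligible error,
$$\sum_{l_1,l_2}\frac1{l_1l_2}\sum_{(k,q_1q_2)=1}H\Big(\frac{l_1x}{kq_1}\Big)\overline{H\Big(\frac{l_2x}{kq_2}\Big)}\rho_{l_1q_2-l_2q_1}(kq_1q_2).$$
Here $0<|l_1q_2-l_2q_1|\le2q_1q_2$. Remove the coprimality condition by Möbius inversion, sum by parts, and apply (4). The expression is $\ll(q_1q_2)^2x^{24/25}(\log x)^2$. Its sum over all pairs is $\ll x^{99/100}(\log x)^2$. ∎

I next describe the factorisations. The density of those $n$ with $p^j\parallel G(n)$ is
$$P_p(j)=\rho(p^j)p^{-j}-\rho(p^{j+1})p^{-j-1}\qquad(j\ge0).$$
Give $s=\prod_{p\le y}p^{j_p}$ the probability $P(s)=\prod_{p\le y}P_p(j_p)$. The expectation of $\log s$ is $\ll\log y$. Put
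$$L=x^\eta,\quad Q=x^{25\eta},\quad M=x^{1-10\eta},\quad y=x^\gamma,\quad z=x^\delta.$$
Here $0<\gamma<\eta$ depends only upon $G$, and is so small that
$$\sum_{s>L}P(s)\le1/10. \tag{5}$$
The constant $\delta\in(0,\gamma)$ will be chosen later. Fix a smooth $F$, supported in $[1/2,1]$, with $0\le F\le1$ and $\widehat F(0)>0$. Let
$$\Phi(\tau)=\widehat F(0)^{-1}\int F(u)u^{2i\tau}\,du.$$

For $v$ in the interval $V=[\log QL,\ 2\log Q-1]$, put $M_v=x^2e^{-v}/M$. Thus $x^{1-40\eta}\le M_v\le x^{1-16\eta}$. Let $\mathcal T_v$ comprise the quintuples $(n,s,q,m,m')$ with $x/2\le n\le x$ and
$$G(n)=sqmm',\qquad s\le L,\qquad v<\log sq\le v+1,\qquad M_v<m\le M,$$
where $s$ has no prime factor above $y$, and $mm'$ has none below $z$. Necessarily $Q<q\le Q^2$. Give each quintuple the weight $F(n/x)$.

For large $x$, the number $G(n)$ has at most $3/\delta$ prime factors $\ge z$, counted with multiplicity. Hence each $n$ occurs in at most $4^{3/\delta}$ quintuples of $\bigcup_v\mathcal T_v$.

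Call a quintuple *degenerate* if $s,q,m,m'$ are not pairwise coprime. In that case $p^2\mid G(n)$ for some $z\le p\le M$. There are therefore $O_\delta(x/z+M)=o(x/\log x)$ degenerate quintuples.

Three means will be used:

- $\mathbf E_v$ is the weighted mean over $\mathcal T_v$.
- $\mathbf E'_v$ is the mean over the $m\in(M_v,M]$ with no prime factor below $z$, weighted by $\rho(m)/m$.
- $\mathbf E''_v$ is the mean over the pairs $(s,q)$ with $s\le L$ and $v<\log sq\le v+1$, weighted by $P(s)\rho(q)/q$.

By (3), taking prime $m$ for the lower bound and an Euler product for the upper,
$$1\ll\sum_m\rho(m)/m\ll1/\delta. \tag{6}$$
Also, when $w=v-\log s$ with $v\in V$ and $s\le L$,
$$\frac{1+o(1)}{2\log Q}\le\sum_{\substack{Q<q\le Q^2\\ w<\log q\le w+1}}\frac{\rho(q)}q\le\frac{1+o(1)}{\log Q}. \tag{7}$$
The upper bound in (7) holds for all real $w$.

**Lemma 2.** *Let $C\ge1$, let $\delta$ be sufficiently small, and put $E=e^{-\eta/\delta}$. For $x\ge x_0(C,\delta)$ and $v\in V$, the total weight of $\mathcal T_v$ is $\gg x/\log x$, and*
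$$\mathbf E_v\big[\alpha(m)\beta(s,q)(n/x)^{2i\tau}\big]=\mathbf E'_v[\alpha]\ \mathbf E''_v[\beta]\ \Phi(\tau)+O(E), \tag{8}$$
$$\mathbf E_v[\alpha(m')]=\mathbf E'_v[\alpha]+O(E), \tag{9}$$
*whenever $|\alpha|,|\beta|\le1$ and $|\tau|\le C$. The implied constants depend only upon $G$.*

*Proof.* Neglecting degenerate quintuples, we may impose $(m,sq)=1$. We may also suppose that $P(s)>0$, since no other $s$ occurs. Define a multiplicative function on the squarefree integers by
$$g_s(p)=\frac{\rho(p^{j+1})}{p\,\rho(p^j)}\qquad(p^j\parallel s,\ j\ge0).$$
If $B$ bounds $\rho$ on prime powers, then $g_s(p)\le\min(B/p,\,1-1/(Bp))$ for $p<z$. The second inequality holds because $P_p(j)>0$. Thus the $g_s$ satisfy a sieve condition of dimension $B$, uniformly in $s$.

The fundamental lemma [9, Lemma 6.3] provides weights $|\omega_d^\pm|\le1$, supported on the squarefree $d\le L$ composed of primes below $z$, with two properties. The sums $\sum_{d\mid m'}\omega_d^\pm$ bound from above and below the indicator that $m'$ has no prime factor below $z$. Moreover,
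$$\sum_d\omega_d^\pm g_s(d)=(1+O(E))\prod_{p<z}(1-g_s(p)).$$

In the unnormalised sum corresponding to (8), replace that indicator by its upper bound. The error is at most the difference between the upper and lower sums formed with $\alpha=\beta=1$, $\tau=0$. In each of these sums fix $s,d$ and apply Lemma 1, with $k=sdm\le x^{1-8\eta}$ and the function $F(u)u^{2i\tau}$. The remainders total $\ll_C L^2x^{1-3\eta}=x^{1-\eta}$.

In the main terms, the factor depending upon $s$ is
$$\frac{\rho(s)}s\prod_{p<z}(1-g_s(p))=(1+o(1))\,\Xi P(s),\qquad \Xi=\prod_{z\le p\le y}\Big(1-\frac{\rho(p)}p\Big)^{-1}\ge1.$$
Indeed, the two sides agree factor by factor, save for a ratio $1+O(1/p)$ at each of the $O_\delta(1)$ primes $p\ge z$ dividing $s$. The condition $(m,sq)=1$ can now be dropped, at a cost $O_\delta(1/z)$ in the sum over $m$.

The total weight is consequently
$$(1+O(E))\,x\widehat F(0)\,\Xi\sum_m\frac{\rho(m)}m\sum_{s,q}P(s)\frac{\rho(q)}q,$$
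which is $\gg x/\log x$ by (5)–(7). Division by it gives (8).

Since $mm'\asymp MM_v$, we have $M_v<m'\le M$ unless $m$ is within a bounded factor of $M_v$ or $M$. Such $m$ have probability $O_\delta(1/\log x)$ under $\mathbf E'_v$. To see this, note that $\rho(m)\le2^{1/\delta}$, and that $\ll U/\log z$ integers up to $U\ge z$ are free of primes below $z$. By (8), the corresponding quintuples have relative weight $O(E)$. On the quintuples with $M_v<m'\le M$, the interchange of $m$ and $m'$ is a weight-preserving bijection. This proves (9). ∎

The central step is that a weak bound for $W$ improves itself.

**Lemma 3.** *There is a constant $C_0\ge1$, depending only upon $G$, such that for each $C\ge1$ there are $\varepsilon\in(0,1)$ and $x_0$ with the following property. Suppose that $x\ge x_0$, that $W(f,x)\le C$, and that for some real $\kappa$ the inequality $|f(G(n))-\kappa|\le\varepsilon$ holds for all but $\varepsilon x$ of the $n\le x$. Then $W(f,x)\le C_0$.*

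*Proof.* We shall choose $\delta$ small in terms of $C$, then $\varepsilon=4^{-3/\delta}E$, and finally $x_0$ large. Let $\lambda$ attain the minimum defining $W(f,x)$, and put $h=f-\lambda\log$. Define
$$X_v(t)=\mathbf E'_v\big[e^{ith(m)}\big],\qquad Z_v(t)=\mathbf E''_v\big[e^{ith(sq)}\big].$$

Each quintuple belongs to $\mathcal T_v$ for a set of $v$ of measure at most 1. The weight of those with exceptional $n$, integrated over $V$, is therefore at most $Ex$. Hence there is a set $V'$, of at least half the measure of $V$, on which their relative weight is $O(E)$.

Let $v\in V'$ and $|t|\le1$. On a quintuple which is neither exceptional nor degenerate,
$$e^{ith(m)}e^{ith(sq)}(n/x)^{2it\lambda}=e^{it\kappa'}e^{-ith(m')}+O(E),$$
where $\kappa'=\kappa-\lambda\log(ax^2)$. Take means and then absolute values. Lemma 2 gives $|X_v(t)Z_v(t)\Phi(t\lambda)|=|X_v(t)|+O(E)$, so that
$$|X_v(t)|^2\big(1-|Z_v(t)\Phi(t\lambda)|^2\big)\ll E. \tag{10}$$

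To use this we need a lower bound for $X_v$ in mean square. Put $\xi=\eta e^{-C-2}$ and $J=\lceil1/\xi\rceil$, and take $\delta<\xi$. By (3) and the hypothesis on $W$, the primes $p\in(x^\xi,x^\eta]$ with $|h(p)|\le1$ satisfy $\sum\rho(p)/p\ge1$.

Draw such primes independently, with probabilities proportional to $\rho(p)/p$, until their product $m$ exceeds $Mx^{-\eta}$. At most $J$ draws are needed, so that $|h(m)|\le J$, and $M_v<m\le M$. The product is squarefree with probability $1-o(1)$. A given squarefree $m$ arises with probability at most $J!\,\rho(m)/m$. In view of (6), the event $|h(m)|\le J$ thus has probability $\gg_C\delta$ under $\mathbf E'_v$.

It follows that two independent copies of $h(m)$ differ by at most 1 with probability $\gg_C\delta^2$. The Fejér kernel
$$K(u)=\int_{-1}^1(1-|t|)e^{itu}\,dt=\Big(\frac{\sin(u/2)}{u/2}\Big)^2$$
is nonnegative, and exceeds $1/2$ for $|u|\le1$. Therefore
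$$I_v:=\int_{-1}^1|X_v(t)|^2\,dt\gg_C\delta^2. \tag{11}$$

For real $u\ne0$ and $0<\theta\le1$, those $t\in[-1,1]$ for which $tu$ is within $\theta\min(1,|u|)$ of $2\pi\mathbb Z$ have measure at most $4\theta$. Taking $\theta=I_v/8$ and using $|X_v|\le1$, we obtain
$$\int_{-1}^1|X_v(t)|^2(1-\cos tu)\,dt\gg I_v^3\min(1,u^2). \tag{12}$$
Now $|Z_v(t)\Phi(t\lambda)|^2$ is the characteristic function of a symmetric random variable $U$. Integrating (10), and applying (11) and (12), gives
$$\mathbf E\min(1,U^2)\ll_C\delta^{-6}e^{-\eta/\delta}.$$
Since $1-\cos tU\le2\min(1,U^2)$ for $|t|\le1$, we can fix $\delta$ so small that
$$|Z_v(t)\Phi(t\lambda)|\ge9/10\qquad(v\in V',\ |t|\le1). \tag{13}$$

*For the rest of the proof, implied constants are independent of $C$ and $\delta$.* As $\Phi$ vanishes at infinity, (13) shows that $\lambda\ll1$.

Fix $t\in[0,1]$, and write $g=e^{ith}$. Summing over $Q<q\le Q^2$ and over all $s$ composed of primes up to $y$, put
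$$S(\tau)=\sum_sP(s)g(s)s^{-i\tau},\qquad D(\tau)=\sum_q\frac{\rho(q)}qg(q)q^{-i\tau},$$
$$\Gamma(v)=\sum_{v<\log sq\le v+1}P(s)\frac{\rho(q)}qg(s)g(q).$$
For $v\in V'$, the estimates (5), (7) and (13) yield
$$|\Gamma(v)|\ge\Big(\frac9{10}\cdot\frac9{10}\cdot\frac12-\frac1{10}+o(1)\Big)\frac1{\log Q}\ge\frac1{4\log Q}.$$
By Plancherel's theorem,
$$\int_{-\infty}^\infty|S(\tau)D(\tau)|^2K(\tau)\,d\tau=2\pi\int_{-\infty}^\infty|\Gamma(v)|^2\,dv\gg\frac1{\log x}.$$

On the other hand $\int_j^{j+1}|D(\tau)|^2d\tau\ll1/\log x$, uniformly in $j$. This follows on applying Plancherel's theorem to the sum of $\rho(q)g(q)q^{-1-ij}$ over $v<\log q\le v+1$. By (7) that sum is $O(1/\log x)$, and it vanishes outside an interval of length $O(\log x)$.

Since $|S|\le1$ and $K(\tau)\ll(1+\tau^2)^{-1}$, there is a $\tau(t)\ll1$ for which $|S(\tau(t))|\gg1$. The Euler factors of $S(\tau)$ are $1-\rho(p)p^{-1}(1-g(p)p^{-i\tau})+O(p^{-2})$. Hence
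$$\sum_{p\le y}\frac{\rho(p)}p\big(1-\cos(th(p)-\tau(t)\log p)\big)\ll1\qquad(0\le t\le1). \tag{14}$$

For bounded $u$, partial summation from (3) gives
$$\sum_{p\le y}\frac{\rho(p)}p(1-\cos(u\log p))=\log(1+|u|\log y)+O(1).$$
The function $(1-\cos u)^{1/2}$ is subadditive. Three applications of (14) therefore show that
$$\tau(t_1+t_2)=\tau(t_1)+\tau(t_2)+O(1/\log y)$$
when $t_1,t_2\ge0$ and $t_1+t_2\le1$.

The bounded function $\varphi(t)=\tau(t)-t\tau(1)$ thus satisfies
$$\varphi(t)=\tfrac12\varphi(2t)+O(1/\log y)\quad(t\le\tfrac12),\qquad \varphi(t)=-\varphi(1-t)+O(1/\log y).$$
Taking suprema, $\varphi\ll1/\log y$. We may accordingly replace $\tau(t)$ by $t\tau(1)$ in (14). Integration over $0\le t\le1$ then gives
$$\sum_{p\le y}\frac{\rho(p)}p\min(1,|h(p)-\tau(1)\log p|)^2\ll1.$$
The primes in $(y,x]$ add $O(1)$, and $\lambda+\tau(1)\ll1$. Thus $W(f,x)\ll1$. ∎

*Proof of Theorem 1.* Apply Lemma 3 with $C=4C_0$, and take $\varepsilon_0=\varepsilon$. Suppose that $x\ge x_0$, and that a unit interval contains $f(G(n))$ for more than $(1-\varepsilon)x$ of the $n\le x$. Each function $f_j=2^{-j}\varepsilon f$, $j\ge0$, then satisfies the concentration hypothesis of the lemma.

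For large $j$ we have $W(f_j,x)\le C_0$. Moreover $W(\sigma f,x)\le\sigma^2W(f,x)$ for $\sigma\ge1$. So $W(f_{j+1},x)\le C_0$ implies $W(f_j,x)\le4C_0$, which the lemma improves to $W(f_j,x)\le C_0$. Descending to $j=0$, we find that $W(f,x)\le C_0\varepsilon^{-2}$.

For $x<x_0$, the quantity $W(f,x)$ is bounded independently of $f$. Any sufficiently large $W_0$ will now serve. ∎

Two further lemmas are needed for the limit theorems. Results like the first, with explicit constants for particular polynomials, are due to Dartyge [1] and to Everest and Harman [5]. What matters here is that the constant does not depend upon the progression.

**Lemma 4.** *There is a $c_0\in(0,1/2)$ with the following property. Fix a residue class $r\pmod k$ and a number $0\le\theta<1$, and let $x$ be large. Amongst the $n\in(\theta x,x]$ in this class, a proportion at least $2c_0$ have no prime factor of $G(n)$ exceeding $n$. A proportion at least $c_0$ have one exceeding $n^{1+c_0}$.*

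*Proof.* Apply Lemma 1 to the primitive part of $G(kt+r)$, at the scale $X=x/k$. Use a function $0\le F\le1$, supported in $(\theta,1)$, of integral at least $(1-\theta)/2$. Count the divisors $pq$ with
$$X^{1-11\eta}<p\le X^{1-10\eta},\qquad X^{25\eta}<q\le X^{50\eta}.$$
By (3), their weighted number is asymptotic to a positive absolute constant times $X\widehat F(0)$. Each value has at most $1/\eta$ such divisors, and the complementary factor is $\ll_k X^{1-14\eta}$. This gives the first assertion.

The second follows by Chebyshev's argument. Let $N$ be the number of $n$ under consideration, and choose a constant $B\ge1$ with $G(n)<(Bx)^2$ for $n\le x$. Then $\sum\log G(n)=(2+o(1))N\log x$. The powers of the primes $p\le Bx$ contribute
$$N\sum_{p\le Bx}\frac{\rho(p)\log p}p+O_k(x)=(1+o(1))N\log x.$$
Each $G(n)$ has at most one remaining prime factor, and a proportion at least $2c_0$ have none. If $\sigma$ is the proportion with a prime factor above $n^{1+c_0}$, then
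$$1\le(1-2c_0)(1+c_0)+\sigma+o(1).$$
Thus $\sigma\ge c_0$ for large $x$. ∎

Write $T_w(n)$ for the sum of $f(p^j)$ over $p^j\parallel G(n)$, $p\le w$. For fixed $w$ this sequence is tight. It is constant on the class $1\pmod k$ when $k$ is a sufficiently high power of $\prod_{p\le w}p$. The next lemma is the usual Turán–Kubilius truncation.

**Lemma 5.** *Suppose that the series (1) converge, and let $\theta>0$. There is a $w_0$ such that, if $w\ge w_0$ and $k$ has no prime factor above $w$, then for all large $x$*
$$|f(G(n))-R(n)-T_w(n)-A(x)+A(w)|\le\theta$$
*for all but $\theta x/k$ of the $n\le x$ in any given class modulo $k$.*

*Proof.* Discard the $n\le x^{1/2}$. Discard also those for which some $p\in(w,x]$ satisfies $p^2\mid G(n)$, or satisfies $p\mid G(n)$ and $|f(p)|>1$. These number
$$\ll\frac xk\Big(\frac1w+\sum_{p>w,\ |f(p)|>1}\frac{\rho(p)}p\Big)+\frac x{\log x}.$$
Only primes with $|f(p)|\le1$ remain.

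By Cauchy's inequality, the sum of $\rho(p)|f(p)|/p$ over those in $(x^{1/4},x]$ tends to zero. They therefore contribute $o(1)$ to $A(x)$, and $o(1)$ in absolute mean to $f(G(n))-R(n)$. For those in $(w,x^{1/4}]$, expansion of the square gives
$$\sum_n\Big(\sum_pf(p)\Big(1_{p\mid G(n)}-\frac{\rho(p)}p\Big)\Big)^2\le\frac xk\sum_{p>w,\ |f(p)|\le1}\frac{\rho(p)f(p)^2}p+O(x^{1/2}).$$
Chebyshev's inequality completes the proof. ∎

*Proof of Theorem 2.* Suppose that $f(G(n))$ is tight. Theorem 1, applied to a small multiple of $f$, shows that $W(f,x)$ is bounded. Let $\lambda$ be a limit point of the minimising values as $x\to\infty$. The series (1) then converge for $h=f-\lambda\log$.

Let $A_h$ be the function $A$ formed with $h$. By tightness and Lemmas 4 and 5, for every large $x$ there is an $n\in(x/2,x]$ such that $G(n)$ has no prime factor above $n$, and
$$f(G(n))=O_f(1),\qquad h(G(n))=A_h(x)+O_f(1).$$
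Hence $2\lambda\log x+A_h(x)$ is bounded. As $A_h(x)\ll\log\log x$, it follows that $\lambda=0$ and that $A(x)$ is bounded.

Whenever the series (1) converge and $A(x)$ is bounded, Lemma 5 shows that $f(G(n))-R(n)$ is tight. Both directions of (i) follow.

Suppose next that $f(G(n))$ has a limiting distribution on every progression. By (i), the series (1) converge and $A(x)$ is bounded. The terms of (2) tend to zero, so the limit points of $A(x)$ fill an interval. If this is not a point, choose in it $a_1,\dots,a_N$, with $N>1/c_0$, at mutual distances exceeding $4\theta$ for some $\theta\in(0,c_0/2)$.

Take $w$ as in Lemma 5, and a class of the kind described before that lemma, on which $T_w$ has a constant value $T$. Let $x\to\infty$ with $A(x)\to a_i$. Lemmas 4 and 5 show that the limit law on this class gives mass at least $c_0$ to the closed interval of centre $T+a_i-A(w)$ and radius $2\theta$. These $N$ intervals are disjoint, which is impossible. Thus (2) converges.

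Finally, suppose that all three series converge. By Lemma 5, for each $\theta>0$ the sequence $f(G(n))-R(n)$ is within $\theta$ of a periodic sequence, outside a set of upper density at most $\theta$. Adding a periodic sequence preserves the property of having a limiting distribution on every progression. On a fixed progression, the approximation changes the mean of a fixed bounded Lipschitz function by $O(\theta)$, and tightness is preserved. Letting $\theta\to0$, we see that $f(G(n))$ has the property if and only if $R(n)$ has. ∎

*Proof of the Corollary.* By Theorem 2 the series (1) converge. Given $\theta\in(0,c_0)$, take $w>p$ as in Lemma 5. Choose two classes, to moduli composed of primes up to $w$, on which the exponent in $G(n)$ of every such prime is constant. Arrange that these exponents agree, except that $p$ has exponent $j$ on one class and 0 on the other.

For large $x$, each class contains a large $n\in\mathcal A$ which has $R(n)=0$ and satisfies the inequality of Lemma 5. Subtraction gives $|f(p^j)|\le2\theta+o(1)$. Hence $f(p^j)=0$.

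In particular, every linear functional on $\mathbb Q_{>0}^{\times}\otimes\mathbb Q$ which annihilates the $G(n)$, $n\in\mathcal A$, also annihilates $p$. So $p$ lies in their span, and we may clear denominators. ∎

It remains to construct the examples. By Lemma 4 there is a set $\mathcal N$, of relative density exactly $c_0$ in every progression, such that for $n\in\mathcal N$ the number $G(n)$ has a prime factor $p_n>n^{1+c_0}$. To obtain it, cut the integers into blocks whose endpoints have ratio tending sufficiently slowly to 1. Split each block into classes modulo $j!$, where $j\to\infty$ sufficiently slowly, and select a proportion $c_0+o(1)$ from each part.

Delete finitely many members of $\mathcal N$. Then $p_n\parallel G(n)$, and the identity
$$G(n)-G(n')=(n-n')(a(n+n')+b) \tag{15}$$
shows that $p_n$ divides no earlier value of $G$. The set $\mathcal B$ of these primes has a convergent sum of reciprocals.

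By altering $f$ on $\mathcal B$, successively in $n$, we can therefore prescribe $f(G(n))$ throughout $\mathcal N$ without affecting the convergence of (1) or (2). This explains the presence of $R$ in Theorem 2. Taking $f(p)=1$ off $\mathcal B$, and prescribing the value 0, justifies the remark after Theorem 1.

*Proof of Theorem 3.* All functions in this proof satisfy $f(p^j)=f(p)$. Let $f_0(p)=\pm1/\log\log p$ for $p>100$, $p\notin\mathcal B$, and let $f_0(p)=0$ otherwise. With independent indicator variables $Y_p$ of means $\rho(p)/p$, let $\chi$ be the characteristic function of the convergent sum
$$\sum_pf_0(p)\big(Y_p-\rho(p)/p\big).$$

The primes with $|t|<\log\log p\le2|t|$ show that $|\chi(t)|\ll e^{-c_1|t|}$ for some $c_1>0$. The same holds with any one factor omitted. Since the variances are summable, differentiation gives $|\chi'(t)|\ll|t|e^{-c_1|t|}$. The sum therefore has a smooth density $\phi$. By Cauchy's inequality and Plancherel's theorem,
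$$\|\phi'\|_1\ll\|t\chi(t)\|_2+\|(t\chi(t))'\|_2\ll1,$$
uniformly in the signs. We can thus fix $\tau>0$, independently of the signs, so that
$$\int\sup_{|w|\le\tau}\phi(u-w)\,du\le1+2\tau\|\phi'\|_1\le(1-c_0)^{-1}.$$

Let $A_0$ be the function $A$ formed with $f_0$. Since $\sum\rho(p)|f_0(p)|/p$ diverges, the signs can be chosen so that $A_0(x)$ has lower and upper limits $-\tau/2$ and $\tau/2$. Take a probability density $\psi$ with $\psi(u)\ge(1-c_0)\phi(u-w)$ for all $u$ and all $|w|\le\tau$.

For large $n\in\mathcal N$, choose independent random numbers $\xi_n$ with densities
$$c_0^{-1}\big(\psi(u)-(1-c_0)\phi(u-A_0(n))\big).$$
Set $\xi_n=0$ for the remaining $n\in\mathcal N$, and $\xi_n=f_0(G(n))$ for $n\notin\mathcal N$.

Consider a class whose modulus is composed of primes in $\mathcal B$. By Lemma 5, the equidistribution of $\mathcal N$, and the fact that $f_0(p)\to0$, the values $\xi_n-A_0(x)$ on the part of this class outside $\mathcal N$ have limiting density $\phi$. On $\mathcal N$ apply the strong law of large numbers, noting that $A_0(n)=A_0(x)+o(1)$ for $x^{1/2}<n\le x$. The terms involving $A_0$ cancel. Almost surely, then, $\xi_n$ has limiting density $\psi$ on each of these countably many classes. Fix such a realisation.

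Define $f(p_n)=\xi_n-f_0(G(n))$ for $n\in\mathcal N$, and $f(p)=f_0(p)$ for $p\notin\mathcal B$. Then
$$f(G(n))=\xi_n+\sum_{\substack{n'\in\mathcal N,\ n'<n\\ p_{n'}\mid G(n)}}f(p_{n'}).$$
By (15), the primes in this sum are $O(n)$. Those exceeding $w$ therefore occur only for a set of $n$ of upper density $\ll\sum_{p\in\mathcal B,\,p>w}1/p$.

The sum over the remaining primes is ultimately periodic, with period composed of primes in $\mathcal B$. When added to $\xi_n$ it gives a sequence with a limiting distribution. Letting $w\to\infty$, we conclude that $f(G(n))$ has a limiting distribution. However, $A(x)-A_0(x)$ converges, and so (2) diverges. ∎
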